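\documentclass[12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bbm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\ck}{\mathbbm k}
\newcommand{\on}{\mathbbm 1}
\newcommand{\co}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bP}{\mathbf P}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
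\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\title[Characters of $GL(X)$ in $Ver_p$]{Characters of simple representations of general linear groups in the Verlinde category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the characters of all simple representations of the group scheme $GL(X)$, for every object $X$ of the Verlinde category $Ver_p$ and every ordering of its simple summands. Utiralova solved this problem for $X=L_m\oplus L_r$ with $m\ne r$. The general answer is expressed through $p$-Kazhdan--Lusztig polynomials of affine type $A$. As a special case we obtain the simple characters of the supergroup $GL(m|l)$ in every odd characteristic.

When the simple summands of $X$ are pairwise nonisomorphic, we also prove that the category of projective $GL(X)$-modules is a quotient of an explicit tensor ideal of tilting modules for an ordinary general linear group.
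\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\ck$ be an algebraically closed field of characteristic $p$. Coulembier, Etingof and Ostrik \cite{CEO23} proved that every Frobenius exact symmetric tensor category of moderate growth over $\ck$ is the representation category of an affine group scheme in the Verlinde category $Ver_p$. This is the modular counterpart of a theorem of Deligne \cite{De}. It gives the groups $GL(X)$, $X\in Ver_p$, the role that general linear supergroups play in characteristic zero, and one would like to know the characters of their simple modules.

Write $X=X_1\oplus\dots\oplus X_k$ with $X_i\simeq L_{n_i}$ simple. Venkatesh \cite{V24} classified the simple $GL(X)$-modules by highest weights, where a weight is a simple module over $T=\prod GL(X_i)$. Kannan \cite{Ka} proved a Steinberg tensor product theorem for them. Utiralova \cite{U} treated the case $k=2$, $n_1\neq n_2$. She computed the multiplicities of Verma modules $M(\mu)$ in indecomposable projective modules by means of circular cap diagrams, and deduced how highest weights depend on the Borel subgroup. If all $n_i$ lie in $\{1,p-1\}$, then $GL(X)$ is a supergroup $GL(m|l)$. Its simple characters are known in characteristic zero (see \cite{B03}), and in characteristic $p$ one has odd reflections \cite{BK} and a Steinberg theorem \cite{Ku}. We know of no earlier character formula for general $X$, or for general $GL(m|l)$ in characteristic $p$.

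In this paper we solve the character problem with no restriction on $X$, on the Borel subgroup, on the highest weight, or on the odd prime $p$. (For $p=2$ the group $GL(X)$ is classical.) Put $n=\sum n_i$. Restricting a tilting $GL_n$-module to the Levi subgroup $\prod GL_{n_i}$ and semisimplifying gives a functor $\Phi$ to $GL(X)$-modules. This functor is not full in general. We show, however, that if the blocks of $\kappa$ are far apart, then the upper part of $\Phi\bT(\kappa)$ is either zero or the upper part of one indecomposable projective module over a thickened Frobenius kernel (Theorem \ref{thm_tilting}).

From this we deduce our main result, Theorem \ref{thm_main}. It expresses every multiplicity $[M(\mu):L(\lambda)]$ through the character of a tilting $GL_n$-module, and hence through $p$-Kazhdan--Lusztig polynomials. It also gives, down to any prescribed depth, the formula
$$
\ch L(\lambda)=\Pi\cdot\sum_\mu c(\mu^\sharp,\lambda^\sharp)\,\ch M(\mu).
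$$
Here $\Pi$ is an explicit finite product and $\mu\mapsto\mu^\sharp$ is an explicit bijection on weights. The integers $c(\mu^\sharp,\lambda^\sharp)$ are coefficients in the Schur expansion of a \emph{single} simple character of an ordinary general linear group. Thus the character problem for the groups $GL(X)$ reduces to the classical one, which it contains as the case $X=\on^{\oplus k}$.

The category $\Rep GL(X)$ has enough projectives when the $n_i$ are distinct, as they are in \cite[Section 9]{U}. In that case we prove a statement with no truncation. On the tensor ideal generated by one simple tilting module, $\Phi$ is full, and its essential image is the category of projective modules (Theorem \ref{thm_proj}).

Several ideas are borrowed. Restriction to a Levi subalgebra followed by a quotient of tilting modules is used for quantum groups in \cite{CEO25}. Verlinde's formula was used to compute certain simple characters of $GL_n$ in \cite{MP}. Semisimplification was combined with tilting resolutions in \cite{Gr} and \cite{BFRSW}. The passage from tilting characters to simple characters is modelled on \cite{An}, \cite{Soe}, \cite{B04} and \cite{So}. Producing projective modules by translation from a typical one follows \cite{B03} and \cite{U}.

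The sections are arranged as follows.
\begin{itemize}
\item Section \ref{s_not} fixes notation and lists the known results that we use.
\item Section \ref{s_ss} extends semisimplification to modules with good filtration and constructs $\Phi$.
\item Section \ref{s_lift} contains the key step: singular weights of $\Phi\bM$ lift to $\bM$.
\item Section \ref{s_frob} treats Frobenius kernels of $GL(X)$.
\item Section \ref{s_char} proves the character formulas.
\item Section \ref{s_proj} describes the projective modules when the $n_i$ are distinct.
\end{itemize}

\section{Notations and preliminaries}\label{s_not}

\subsection{Notations and assumptions}
\begin{itemize}
\item We assume $p>2$. The simple objects of $Ver_p$ are $L_1=\on,L_2,\dots,L_{p-1}$. For $c\ge2$ and $s>p-c$ one has $S^s(L_c)=0$, see \cite{V24}.
\item We fix $X=X_1\oplus\dots\oplus X_k$ with $k\ge 2$ and $X_i=L_{n_i}$, and put $n=\sum n_i$. The order of the summands is arbitrary, so all Borel subgroups of \cite[Section 8]{U} are covered.
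\item We put $G=GL(X)$ and $T=\prod GL(X_i)$. The block triangular subgroups are $B^\pm=T\ltimes N^\pm$. Modules over $T$, and over groups containing it, are always compatible with the fundamental group of $Ver_p$.
\item Bold letters refer to ordinary groups. Let $E=\bigoplus E_i$ with $E_i=\ck^{n_i}$. Put $\bG=GL(E)$ and $\bL=\prod GL(E_i)$, and let $\bP^\pm=\bL\ltimes\bU^\pm$ be the block triangular subgroups.
\item For a dominant weight $\nu$ of $\bG$ we have the Weyl, induced and indecomposable tilting modules $\Delta(\nu)$, $\nabla(\nu)$, $\bT(\nu)$. The Weyl character $\chi(\nu)$ is defined for all $\nu\in\Z^n$ by Weyl's formula. A subscript $\bL$ denotes the same notions for $\bL$. Categories of tilting modules are denoted by $\mathcal T(-)$.
\end{itemize}

\subsection{Tilting modules}
The following facts can be found in \cite[II.4, II.6, II.E]{Ja}; for tilting resolutions see also \cite{Gr}.
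\begin{itemize}
\item Tensor products and restriction to $\bL$ preserve good filtrations and tilting modules.
\item A module with a good filtration has a finite left resolution by tilting modules. For $\nabla(\nu)$ one may take $\bT(\nu)$ in degree zero and sums of $\bT(\nu')$ with $\nu'<\nu$ in higher degrees. The functor $K^b(\mathcal T)\to D^b(\Rep)$ is a monoidal equivalence.
\item Every map from $\Delta(\nu)$ to a tilting module extends to $\bT(\nu)$.
\end{itemize}
Put $\rho=(n-1,\dots,1,0)$. We call the entries of $\nu+\rho$ the \textbf{beads} of $\nu$, and the multiset of their residues modulo $p$ the \textbf{content} of $\nu$. By the linkage principle, $\Rep\bG$ is a direct sum of subcategories indexed by contents.

\subsection{Weights and characters}
We cut $\nu\in\Z^n$ into blocks $\nu^{(i)}\in\Z^{n_i}$ and put
$$
\deg\nu=(|\nu^{(1)}|,\dots,|\nu^{(k)}|),\qquad \hgt\nu=-\sum_i i\,|\nu^{(i)}|,\qquad \gap\nu=\min_{i<k}\big(\nu^{(i)}_{n_i}-\nu^{(i+1)}_1\big).
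$$
All $\bL$-modules and $T$-modules are graded by the \textbf{height} $\hgt$. The \textbf{depth} of a component is the distance from its height to the top height. Let $\mathcal X\subset\Z^n$ be the group of weights that are constant on blocks.

A weight is \textbf{admissible} if in each block the beads strictly decrease and differ by less than $p$. Let $\Lambda$ be the set of admissible weights. For $\mu\in\Lambda$ the module $\bV_\mu=\Delta_\bL(\mu)=\nabla_\bL(\mu)=\bT_\bL(\mu)$ is simple. By \cite{GM}, \cite{V24} and \cite[Section 5]{U}, semisimplification is a full symmetric monoidal functor
$$
\bS:\mathcal T(\bL)\to Ver_p(GL_{n_1})\boxtimes\dots\boxtimes Ver_p(GL_{n_k})\simeq\Rep T
$$
to a semisimple category. It sends $E_i$ to $X_i$ and kills $\bT_\bL(\nu)$ for $\nu\notin\Lambda$. The objects $V_\mu=\bS\bV_\mu$, $\mu\in\Lambda$, are the simple $T$-modules.

Let $K$ be the Grothendieck ring of $\Rep T$, and let $\widehat K$ be its completion in the direction of low heights. We write $f\equiv_hg$ if $f$ and $g$ agree in heights $\ge h$. The functor $\bS$ induces a ring homomorphism $f\mapsto\ov f$ from the character ring of $\bL$ to $K$. By \cite{GM} it is given by the following rule. We have $\ov{\chi_\bL(\mu)}=[V_\mu]$ for $\mu\in\Lambda$. In general, $\ov{\chi_\bL(\nu)}$ changes sign when two beads of one block are swapped, and is unchanged when $p$ is added to one bead and subtracted from another bead of the same block. In particular it vanishes if two beads of one block are congruent.

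Let $\det_i$ and $q_i$ be the simple $T$-modules with $i$-th block $(1,\dots,1)$ and $(p-n_i+1,1,\dots,1)$ respectively, and with all other blocks zero. Put $y_i=(-1)^{n_i-1}q_i\in K$.

\begin{lemma}\label{l_q}
\begin{enumerate}
\item Adding $p$ to a bead of block $i$ multiplies $\ov{\chi_\bL(\nu)}$ by $y_i$. The object $q_i$ is invertible. For a symmetric Laurent polynomial $f$ in the variables $z_a$ of block $i$, we have $\ov{f(z^p)}=f(y_i,\dots,y_i)$.
\item $V_\mu$ is invertible if and only if the residues in each block form a cyclic interval. An invertible $T$-module is determined by its degree.
\end{enumerate}
\end{lemma}
\begin{proof}
We work with one block, of size $m$, and drop the index $i$.

(1) The additive map $\psi:z^{\nu+\rho}\mapsto\ov{\chi_\bL(\nu)}$ satisfies $\psi(fg)=\ov f\psi(g)$ for symmetric $f$. By the rule above, $\psi(z_a^pg)$ does not depend on $a$. Hence $m\psi(z_a^pg)=\ov{\sum_b z_b^p}\cdot\psi(g)$. Taking $g=z^\rho$ and $a=m$ gives $\ov{\sum_b z_b^p}=my$. So $\psi(z_a^pg)=y\psi(g)$ for all $g$, and the claims follow.

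(2) By (1), tensoring with $q$ adds $p$ to the lowest bead. So a weight whose residues form an interval corresponds to $\det^aq^b$ for some $a,b$, and this is invertible. Conversely, by Pieri's rule, the tensor product of $V_\mu$ with the tautological object has one summand for each maximal cyclic interval of residues. If $V_\mu$ is invertible, this product is simple. Finally, $\det^p=q^m$ and $\gcd(m,p)=1$, so $\det^aq^b$ is determined by $am+bp$.
\end{proof}

\begin{definition}\label{def_dagger}
Put $e_{ij}=\min(n_i,n_j)-\delta_{n_i,n_j}$ and
$$
\Pi=\prod_{i<j}(1-y_j/y_i)^{e_{ij}},\qquad \beta=\prod_{i<j}{\det}_i^{n_j}\,{\det}_j^{-n_i}\,(q_j/q_i)^{e_{ij}}.
$$
Define the involution $\mu\mapsto\mu^\dagger$ of $\Lambda$ by $V_{\mu^\dagger}=V_\mu^*\otimes\beta^{-1}$.
\end{definition}

For $\mu\in\Lambda$ let $M(\mu)=Dist(G)\otimes_{Dist(B^+)}V_\mu$ be the Verma module and $L(\mu)$ its simple quotient. Every simple $G$-module is some $L(\mu)$, see \cite{V24} and \cite[Section 8]{U}. Define $d_{\mu\lambda}=[M(\mu):L(\lambda)]$ by
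$$\ch M(\mu)=\sum_\lambda d_{\mu\lambda}\ch L(\lambda)\quad\text{in }\widehat K.$$
Then $d_{\lambda\lambda}=1$. If $\mu\ne\lambda$ and $d_{\mu\lambda}\neq0$, then $\deg\mu-\deg\lambda$ is a nonempty sum of positive roots of $GL_k$.

\section{Semisimplification of modules with good filtration}\label{s_ss}

\subsection{Definition and properties}
Let $\bM$ be an $\bL$-module with a good filtration, and let $\bM_\bullet$ be a finite tilting resolution. Put
$$\bS_j\bM=H_j(\bS\bM_\bullet),$$
and extend this to infinite direct sums. Since $K^b(\mathcal T(\bL))\simeq D^b(\Rep\bL)$ monoidally, the $\bS_j$ are well defined functors. They have the following properties.
\begin{enumerate}
\item[(S1)] Short exact sequences give long exact sequences. On tilting modules $\bS_0=\bS$ and $\bS_{>0}=0$.
\item[(S2)] The functor $\bS_*=\bigoplus_j\bS_j$ to graded objects is symmetric monoidal, by the K\"unneth formula. In particular so is $\bS_0$.
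\item[(S3)] $\bS_0\nabla_\bL(\nu)=0$ for $\nu\notin\Lambda$, because it is a quotient of $\bS\bT_\bL(\nu)$.
\item[(S4)] Every map $V_\mu\to\bS_0\bM$ comes from a map $\bV_\mu\to\bM$. Indeed, it lifts to $\bS\bM_0$, and $\bS$ is full.
\end{enumerate}

\subsection{Symmetric algebras}

\begin{lemma}\label{l_sym}
Let $W=E_i^*\otimes E_j$.
\begin{enumerate}
\item If $i\ne j$, then $\bS_0S(W)\simeq\bigoplus_\pi V_\pi^*\boxtimes V_\pi$. Here $\pi$ runs over the partitions that are admissible for both $GL_{n_i}$ and $GL_{n_j}$.
\item For all $i,j$, the natural algebra map $\phi:S(X_i^*\otimes X_j)\to\bS_0S(W)$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Cauchy's formula \cite{ABW}, $S(W)$ has a good filtration with one factor $\nabla(\pi^*)\boxtimes\nabla(\pi)$ for each partition $\pi$ with at most $\min(n_i,n_j)$ rows. Here $\pi^*=-w_0\pi$. By (S1) and (S3), it suffices to show that $\bS_1$ of such a factor contains no $V_{\pi'}^*\boxtimes V_{\pi'}$, since then all connecting maps to $\bS_0$ vanish. By the K\"unneth formula, a simple summand of this $\bS_1$ has first tensor factor $V_\pi^*$ or second tensor factor $V_\pi$. This forces $\pi'=\pi$. But then $\nabla(\pi^*)\boxtimes\nabla(\pi)$ is tilting, and its $\bS_1$ is zero.

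(2) Suppose first that $i\neq j$. By (S4), each simple summand of $\bS_0S^s(W)$ comes from a highest weight vector in $S^s(W)$. By Cauchy's formula, such a vector is a multiple of a product of corner minors. A minor of size $a<p$ is the image of a highest weight vector of $W^{\otimes a}$, namely $1/a!$ times the tensor antisymmetrized in both factors. So our vector lifts to a highest weight vector of $W^{\otimes s}$, and $\phi$ is surjective.

Next, $\phi$ is a map of graded Hopf algebras with primitive generators, and it is bijective in degrees $\le1$. So the lowest degree component of $\Ker\phi$ is primitive and has degree $\geq2$. Decompose $X_i^*\otimes X_j=\bigoplus L_c$ in $Ver_p$. The primitive part of $\bigotimes S(L_c)$ is the sum of the primitive parts of the factors. For $c\geq2$, the algebra $S(L_c)$ lives in degrees $s<p$. It has no primitives of degree $s\ge 2$, since the composite $S^s\to S^{s-1}\otimes S^1\to S^s$ is multiplication by $s$.

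The summand $L_1$ occurs only if $n_i=n_j$, and then once. So if $\Ker\phi\ne0$, then $n_i=n_j$ and $\Ker\phi$ contains a power of the generator of $S(L_1)$. Then $\bS_0S(W)$ has finite length, which contradicts (1).

For $i=j$, apply the above to $GL_{n_i}\times GL_{n_i}$ and restrict to the diagonal. This restriction preserves tilting modules and negligible morphisms, so it commutes with $\bS_0$.
\end{proof}

Let $\bL$ act on coordinate rings by conjugation. The rings $\co(\End E)$ and $\co(\bU^\pm)$ are tensor products of algebras $S(E_i^*\otimes E_j)$. Therefore
\begin{equation}\label{eq_coord}
\bS_0\co(\End E)=\co(\End X),\qquad \bS_0\co(\bU^\pm)=\co(N^\pm).
\end{equation}
These identifications respect the comultiplications and the restriction maps, as one sees on generators.

Put $R=\ch\co(N^+)$. By Lemma \ref{l_sym}, the graded dual $Dist(N^-)$ of $\co(N^-)$ also has character $R$. So $\ch M(\mu)=R\,[V_\mu]$.

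\begin{lemma}\label{l_char}
Let $i<j$ and $m=\min(n_i,n_j)$. Put $R_{ij}=(1-y_j/y_i)^m\,\ov{\ch S(E_i^*\otimes E_j)}$. Then $R_{ij}\in K$ and
$$
\ch S(X_i^*\otimes X_j)=\frac{R_{ij}}{(1-q_j/q_i)^{\delta_{n_i,n_j}}},\qquad R_{ij}={\det}_i^{n_j}{\det}_j^{-n_i}(q_j/q_i)^m\,R_{ij}^*.
$$
In particular $R=\Pi\cdot\ov{\ch\co(\bU^+)}$.
\end{lemma}
\begin{proof}
We treat the case $m=n_i\le n_j$. The other case is obtained by exchanging the roles of $E_i^*$ and $E_j$.

Put $\eta_s=\ov{\ch S^sE_j}$. By Lemma \ref{l_q}, $\eta_{s+p}=y_j\eta_s$ for $s>-n_j$. Hence $\eta_s=0$ for $p-n_j<s<p$, and
$$
(1-y_ju^p)\sum_{s\ge0}\eta_su^s=\sum_{0\le s\le p-n_j}\eta_su^s.
$$
Substitute $u=z_a^{-1}$, multiply over the variables $z_a$ of block $i$, and apply the bar map. By Lemma \ref{l_q}, the left side becomes $R_{ij}$. By the Jacobi--Trudi formula, the right side becomes $\sum[V_\pi^*\boxtimes V_\pi]$, summed over $\pi$ inside the $m\times(p-n_j)$ rectangle.

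If $n_i<n_j$, these are exactly the partitions in Lemma \ref{l_sym}(1). If $n_i=n_j$, every admissible partition is obtained from a unique one in the rectangle by repeatedly adding $p$ to the lowest bead. This proves the first formula.

For the second, dualize the identity $R_{ij}\cdot\ov{\prod_{a,b}(1-z_b/z_a)}=(1-y_j/y_i)^m$, where $a$ and $b$ run over blocks $i$ and $j$, and compare the result with the identity itself. The sign that appears is $(-1)^{m+n_in_j+m(n_i-n_j)}=1$.
\end{proof}

Weyl's character formula now gives
\begin{equation}\label{eq_weyl}
\ov{\chi(\nu)}=\Pi^{-1}R\sum_w(-1)^{\ell(w)}\,\ov{\chi_\bL(w\cdot\nu)},
\end{equation}
where $w$ runs over representatives of the cosets $(\prod S_{n_i})\backslash S_n$.

\subsection{The functor \texorpdfstring{$\Phi$}{Phi}}

\begin{theorem}\label{thm_Phi}
There is a symmetric monoidal functor $\Phi:\mathcal T(\bG)\to\Rep G$ with $\Phi E=X$ and $(\Phi\bM)|_T=\bS(\bM|_\bL)$. The coaction of $\co(N^\pm)$ on $\Phi\bM$ is obtained by applying $\bS_0$ to the coaction of $\co(\bU^\pm)$ on $\bM$.
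\end{theorem}
\begin{proof}
Let $\bM$ be polynomial. Apply $\bS_0$ to the $\bL$-equivariant coaction $\bM\to\bM\otimes\co(\End E)$. By \eqref{eq_coord} and (S2), $\bS\bM$ becomes an $\co(\End X)$-comodule, and hence a $G$-module. This construction is functorial and monoidal, and $N^\pm$ act as stated.

The resulting action of $T$ depends only on the $\bL$-module $\bM$, functorially and monoidally, and it is the tautological action on each $\bS E_i$. Since $n_i<p$, every indecomposable polynomial tilting $\bL$-module is a summand of a tensor product of copies of the $E_i$. So this action of $T$ is the given one.

In general, put $\Phi\bM=\Phi(\bM\otimes\det^a)\otimes\Phi(\det)^{-a}$ for large $a$.
\end{proof}

\begin{remark}
The functor $\Phi$ is not full in general. The symmetric group $S_s$ spans $\End_\bG(E^{\otimes s})$, but by \cite{CEKO} it need not span $\End_G(X^{\otimes s})$, even when $X$ is a super vector space.
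\end{remark}

\section{Lifting singular weights}\label{s_lift}

\begin{definition}
Let $h\in\Z$. A dominant weight $\nu$ is \textbf{$h$-deep} if $\gap\nu\ge2(\hgt\nu-h)$. A tilting $\bG$-module is $h$-deep if it is a sum of modules $\bT(\nu)$ with $\nu$ $h$-deep.
\end{definition}

\begin{lemma}\label{l_deep}
Let $\nu$ be $h$-deep.
\begin{enumerate}
\item Every dominant $\nu'\le\nu$ is $h$-deep.
\item The natural map of $\bP^+$-modules $\nabla(\nu)\to\ind_\bL^{\bP^+}\nabla_\bL(\nu)=\nabla_\bL(\nu)\otimes\co(\bU^+)$ is bijective in heights $\geq h$. In particular $\ov{\chi(\nu)}\equiv_h\Pi^{-1}R\,\ov{\chi_\bL(\nu)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Subtracting a simple root of $\bL$ preserves the height and decreases none of the differences in the definition of $\gap$. Subtracting any other simple root lowers the height by one and the gap by at most two.

(2) The map is injective, since it is nonzero on the one-dimensional space of highest weight vectors. If $w\notin\prod S_{n_i}$, then $w\cdot\nu\le s\cdot\nu$ for some simple reflection $s\notin\prod S_{n_i}$. Hence $\hgt(w\cdot\nu)<\hgt\nu-\gap\nu$, and so $\hgt(w\cdot\nu)<h$. By Weyl's formula the two characters agree in heights $\ge h$.
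\end{proof}

If $\mu$ is dominant and admissible, then $V_\mu$ occurs exactly once in $\Phi\bT(\mu)$, and it lies in the top height. So it is a $B^+$-submodule and a $B^-$-quotient.

\begin{theorem}\label{thm_lift}
Let $\bM$ be an $h$-deep tilting module, and let $\mu\in\Lambda$ with $\hgt\mu\ge h$.
\begin{enumerate}
\item $\Ext^j_{B^+}(V_\mu,\Phi\bM)=0=\Ext^j_{B^-}(\Phi\bM,V_\mu)$ for $j>0$.
\item If $V_\mu\to\Phi\bM$ is a nonzero $B^+$-map, then $\mu$ is dominant, and the map is the restriction of $\Phi f$ for some $f:\bT(\mu)\to\bM$. Dually, every nonzero $B^-$-map $\Phi\bM\to V_\mu$ is induced by some $g:\bM\to\bT(\mu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The statements about $B^-$ are the statements about $B^+$ for $\bM^*$ and the reversed order of summands. So we consider only $B^+$.

For a $B^+$-module $Y$ we have $\Ext^j_{B^+}(V_\mu,Y)=\Hom_T(V_\mu,H^j(N^+,Y))$. The cohomology is computed by the Hochschild complex $Y\otimes\co(N^+)^{\otimes\bullet}$. Since $\co(N^+)$ lives in heights $\le0$, the part of this complex in heights $\geq h$ depends only on the submodule $Y_{\ge h}$. Call $Y$ \emph{acyclic} if $H^{>0}(N^+,Y)$ vanishes in heights $\ge h$. If a submodule $Y'\subset Y$ is acyclic, then $Y$ is acyclic if and only if $Y/Y'$ is. In that situation $Y^{N^+}\to(Y/Y')^{N^+}$ is onto in heights $\ge h$.

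We may assume $\bM=\bT(\nu)$, and we argue by induction on $\nu$. Choose a tilting resolution
$$
0\to\bM_s\to\dots\to\bM_1\to\bM_0=\bT(\nu)\to\nabla(\nu)\to0
$$
in which $\bM_1,\dots,\bM_s$ have only weights $<\nu$. These modules are $h$-deep by Lemma \ref{l_deep}, so the theorem holds for them. Let $C_\bullet=\Phi\bM_\bullet$, with cycles $\mathcal Z_j$, boundaries $\mathcal B_j$ and homology $\mathcal H_j$.

\emph{Step 1. Each $\mathcal H_j$ is acyclic, and in heights $\ge h$ the object $\mathcal H_0^{N^+}$ is concentrated in height $\hgt\nu$.}

Put $A=\co(\bU^+)$. By (S2), $\bS_*A$ is a nonnegatively graded Hopf algebra. Its degree zero part $\co(N^+)$ is both a Hopf subalgebra and a Hopf quotient. If $\mathbf Y$ is a $\bP^+$-module with a good filtration over $\bL$, then the composite
$$
\bS_j\mathbf Y\to\bS_j(\mathbf Y\otimes A)\to\bS_j\mathbf Y\otimes\bS_0A
$$
makes $\bS_j\mathbf Y$ a $B^+$-module. The K\"unneth projection commutes with connecting maps in $\mathbf Y$, so the long exact sequences (S1) consist of $B^+$-maps. Cutting our resolution into short exact sequences, we get $\mathcal H_j\simeq\bS_j\nabla(\nu)$ as $B^+$-modules.

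By Lemma \ref{l_deep}, in heights $\geq h$ we may replace $\nabla(\nu)$ by $\mathbf Y=\nabla_\bL(\nu)\otimes A$. This is a Hopf module over $A$. Therefore $\bS_*\mathbf Y$ is a Hopf module over $\bS_*A$, and each $\bS_j\mathbf Y$ is a Hopf module over $\co(N^+)$. The fundamental theorem on Hopf modules, valid in any braided tensor category \cite{Ta}, gives
$$\bS_j\mathbf Y\simeq(\bS_j\mathbf Y)^{N^+}\otimes\co(N^+).$$
Such a module has no higher cohomology. For $j=0$ the invariants are $\bS_0\nabla_\bL(\nu)$, which lies in height $\hgt\nu$.

\emph{Step 2. The module $C_0$ is acyclic.}

Consider the exact sequences
$$
0\to\mathcal B_j\to\mathcal Z_j\to\mathcal H_j\to0,\qquad 0\to\mathcal Z_j\to C_j\to\mathcal B_{j-1}\to0.
$$
We have $\mathcal B_s=0$, and $C_j$ is acyclic for $j\ge1$. By descending induction on $j$, all $\mathcal B_j$ and $\mathcal Z_j$ are acyclic. In particular so is $C_0=\mathcal Z_0$. This proves (1).

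\emph{Step 3. Every $B^+$-map $a:V_\mu\to C_0$ comes from a $\bP^+$-map $\bV_\mu\to\bT(\nu)$.}

Suppose $\hgt\mu=\hgt\nu$. Since $\bS$ is full, $a$ comes from an $\bL$-map into the top height of $\bT(\nu)$, and this is a $\bP^+$-map. Now suppose $\hgt\mu<\hgt\nu$. By Step 1, $a$ lands in $\mathcal B_0^{N^+}$. As $\mathcal Z_1$ is acyclic, $a$ lifts to $C_1^{N^+}$. It remains to apply the induction hypothesis to $\bM_1$.

Finally, a nonzero $\bP^+$-map $\bV_\mu\to\bT(\nu)$ gives a highest weight vector of weight $\mu$. So $\mu$ is dominant, and the map extends to $\Delta(\mu)$ and then to $\bT(\mu)$. This proves (2).
\end{proof}

\begin{corollary}\label{cor_pair}
Let $\kappa$ be $h$-deep, and let $\mu\in\Lambda$ with $\hgt\mu\geq h$. Suppose that a $B^+$-map $V_\mu\to\Phi\bT(\kappa)$ and a $B^-$-map $\Phi\bT(\kappa)\to V_\mu$ have nonzero composite. Then $\mu=\kappa$.
\end{corollary}
\begin{proof}
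Lift the maps to $f$ and $g$ as in the theorem. Then $\Phi(gf)$ acts on $V_\mu$ by a nonzero scalar. So $gf\in\End\bT(\mu)$ is not nilpotent, and hence is invertible. Thus $\bT(\mu)$ is a summand of $\bT(\kappa)$.
\end{proof}

\section{Frobenius kernels}\label{s_frob}

\subsection{Triangular decomposition}
We recall the Frobenius morphism from \cite{Ka} in coordinates. If $n_i=n_j$, let $x_{ij}\in\Hom(\on,\co(G))$ be $1/n_i$ times the trace of the $(i,j)$ block. Otherwise put $x_{ij}=0$.

Let $A$ be a commutative algebra in $Ver_p$, and let $J$ be the ideal generated by its nontrivial simple subobjects. Since $S^p(L_c)=0$ for $c\ge2$, the ideal $J$ is locally nilpotent, and the $p$-th power map kills $\Hom(\on,J)$. So $g\mapsto(x_{ij}(g)^{p^r})$ is a homomorphism $G\to GL_k$ for each $r\ge1$. Let $H_r\subset G$ be the preimage of the diagonal torus, and put $N_r^\pm=N^\pm\cap H_r$. If the $n_i$ are distinct, then $H_r=G$.

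\begin{lemma}\label{l_Hr}
\begin{enumerate}
\item The product maps $N_r^\mp\times T\times N_r^\pm\to H_r$ are isomorphisms.
\item Every $\xi\in p^r\mathcal X$ extends to a character of $H_r$.
\item The algebras $\co(N_r^\pm)$ have finite length. They agree with $\co(N^\pm)$ in heights of absolute value less than $p^r$.
\item Put $R_r=\ch\co(N_r^+)$. Then $\ch\co(N_r^-)=R_r^*$, and $R_r=\beta\,\omega_rR_r^*$ for some character $\omega_r$ of $H_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A point of $H_r(A)$ is block diagonal modulo a nilpotent ideal. So block Gaussian elimination writes it uniquely as $u^\mp tu^\pm$. Applying the homomorphism to $GL_k$ shows that $u^\pm\in N^\pm_r(A)$.

(2) Modulo $J$, the function $\det_i$ on $T$ equals $x_{ii}^{n_i}$. So $\det_i^{p^r}$ is the restriction of the character $x_{ii}^{n_ip^r}$ of $H_r$.

(3), (4) The algebra $\co(N_r^+)$ is the quotient of $\bigotimes_{i<j}S(X_i^*\otimes X_j)$ by the $p^r$-th powers of the polynomial generators $x_{ij}$ with $n_i=n_j$. The same holds for $N_r^-$. The torus $T$ acts on $x_{ij}^p$ by a character, which is $q_j/q_i$ by Lemma \ref{l_q}(2). By Lemma \ref{l_char},
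$$
R_r=\prod_{i<j}R_{ij}\prod_{i<j,\ n_i=n_j}\frac{1-(q_j/q_i)^{p^{r-1}}}{1-q_j/q_i}.
$$
The claims follow, with $\omega_r=\prod_{i<j,\ n_i=n_j}(q_j/q_i)^{p^{r-1}}$. Each factor of $\omega_r$ is the restriction of a character $(x_{jj}/x_{ii})^{p^r}$ of $H_r$.
\end{proof}

\subsection{Projective modules}
The following constructions are standard; compare \cite[II.9, II.11]{Ja} and \cite[Section 9.2]{U}. Put
$$
Z_r(\mu)=\big(\ind_{TN_r^+}^{H_r}V_\mu^*\big)^*,\qquad Z_r'(\mu)=\ind_{TN_r^-}^{H_r}V_\mu.
$$
By Lemma \ref{l_Hr}, the induction functors are exact, and both modules have character $R_r[V_\mu]$. Hence
\begin{equation}\label{eq_shapiro}
\Ext^j_{H_r}(Z_r(\mu),Y)=\Ext^j_{TN_r^+}(V_\mu,Y),\qquad \Ext^j_{H_r}(Y,Z'_r(\mu))=\Ext^j_{TN_r^-}(Y,V_\mu).
\end{equation}
It follows that $\Ext^j(Z_r(\mu),Z_r'(\nu))$ is $\ck$ if $j=0$ and $\mu=\nu$, and is zero otherwise. The image $L_r(\mu)$ of $Z_r(\mu)\to Z'_r(\mu)$ is the simple head of $Z_r(\mu)$. These are all the simple $H_r$-modules.

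The modules $(\ind_T^{H_r}V_\mu)^*$ are projective of finite length. So $\Rep H_r$ has enough projectives, and, as in any such tensor category, duals of projectives are projective \cite[Section 6.1]{EGNO}. A projective module $P$ is free over the connected graded algebra $Dist(N_r^-)$. Hence a simple $T$-summand $V_\mu$ of top height generates a copy of $Z_r(\mu)$, and the quotient is again free. Thus $P$ has a filtration by modules $Z_r(\mu)$, with the higher $\mu$ at the bottom. Dually, $P$ has a filtration by modules $Z'_r(\mu)$, with the higher $\mu$ at the top. For the projective cover $P_r(\lambda)$ of $L_r(\lambda)$ we get BGG reciprocity:
$$
[P_r(\lambda):Z_r(\mu)]=\dim\Hom(P_r(\lambda),Z'_r(\mu))=[Z_r(\mu):L_r(\lambda)].
$$

\begin{lemma}\label{l_Q}
\begin{enumerate}
\item The indecomposable projective $H_r$-modules are $Q_r(\kappa):=P_r(\kappa^\dagger)^*\otimes\omega_r$ for $\kappa\in\Lambda$. The top height component of $Q_r(\kappa)$ is $V_\kappa$, and
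$$[Q_r(\kappa):Z_r(\mu)]=[Z_r(\mu^\dagger):L_r(\kappa^\dagger)].$$
\item The characters of $L(\lambda)$ and $L_r(\lambda)$ agree in depths less than $p^r$. If $\hgt\mu-\hgt\lambda<p^r$, then $d_{\mu\lambda}=[Z_r(\mu):L_r(\lambda)]$.
\item Let $\xi\in p^r\mathcal X$. In the same ranges, $\ch L(\lambda+\xi)=[V_\xi]\ch L(\lambda)$ and $d_{\mu+\xi,\lambda+\xi}=d_{\mu\lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma \ref{l_Hr}(4), $\omega_r\ch Z_r(\mu)^*=\ch Z_r(\mu^\dagger)$. Now use BGG reciprocity and the fact that $\dagger$ reverses the order of heights.

(2) The subobject $Dist(N_r^-)V_\lambda$ of $M(\lambda)$ is $Z_r(\lambda)$, and it agrees with $M(\lambda)$ in depths less than $p^r$. In depth $a$, the maximal submodule of $M(\lambda)$ is the largest subobject killed by the height $a$ part of $Dist(N^+)$. The same holds for $Z_r(\lambda)$ and $Dist(N_r^+)$. These two conditions coincide for $a<p^r$. The claim about $d_{\mu\lambda}$ follows by comparing characters.

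(3) This follows from (2) and Lemma \ref{l_Hr}(2).
\end{proof}

\section{Characters of \texorpdfstring{$GL(X)$}{GL(X)}-modules}\label{s_char}

\subsection{Images of indecomposable tilting modules}
For $\kappa\in\Lambda$ put
$$\tau_\kappa=\sum_{\mu\in\Lambda}d_{\mu^\dagger\kappa^\dagger}[V_\mu]\in\widehat K.$$

\begin{theorem}\label{thm_tilting}
Let $D\geq0$ and $p^r>D$. Let $\kappa$ be dominant with $\gap\kappa\ge2D$, and put $h=\hgt\kappa-D$.
\begin{enumerate}
\item If $\kappa\notin\Lambda$, then $\ch\Phi\bT(\kappa)\equiv_h0$.
\item If $\kappa\in\Lambda$, then $\ch\Phi\bT(\kappa)\equiv_h\ch Q_r(\kappa)\equiv_hR\,\tau_\kappa$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $Y=\Phi\bT(\kappa)$. The weight $\kappa$ is $h$-deep.

(1) Suppose $Y_{\ge h}\neq0$, and let $V_\mu$ be a simple summand of top height. Its inclusion is a $B^+$-map, and the projection onto it is a $B^-$-map. By Corollary \ref{cor_pair}, $\kappa=\mu\in\Lambda$, a contradiction.

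(2) The second congruence follows from Lemma \ref{l_Q}, so we prove the first. The heights of $Y$ are at most $h+D$, and $D<p^r$. So in heights $\ge h$ the Hochschild complexes of $Y$ for $N^+$ and $N_r^+$ coincide, and dually for $N^-$. By \eqref{eq_shapiro} and Theorem \ref{thm_lift},
\begin{equation}\label{eq_van}
\Ext^1_{H_r}(Z_r(\mu),Y)=0=\Ext^1_{H_r}(Y,Z_r'(\mu))\quad\text{for }\hgt\mu\ge h.
\end{equation}
For the same reason, when $\hgt\mu\geq h$, every $TN_r^+$-map $V_\mu\to Y$ is a $B^+$-map, and every $TN_r^-$-map $Y\to V_\mu$ is a $B^-$-map.

Let $Q=Q_r(\kappa)$. Let $Q'\subset Q$ be the submodule filtered by the $Z_r(\mu)$ with $\hgt\mu\ge h$. Let $Q''$ be the quotient of $Q$ filtered by the $Z_r'(\mu)$ with $\hgt\mu\geq h$. The maps $Q'\to Q\to Q''$ are bijective in heights $\ge h$.

The copy of $V_\kappa$ in $Y$ gives maps $Z_r(\kappa)\to Y\to Z'_r(\kappa)$ whose composite is nonzero on $V_\kappa$. By \eqref{eq_van}, the first extends to $f:Q'\to Y$ and the second lifts to $g:Y\to Q''$. Since $\Ext^1(Q/Q',Q'')=0$, the map $gf$ extends to $Q\to Q''$. Since $Q$ is projective, it then lifts to an endomorphism of $Q$. This endomorphism is nonzero on $V_\kappa$, so it is not nilpotent, and hence it is invertible. Therefore $gf$ is bijective in heights $\ge h$. In these heights,
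$$Y=\im f\oplus\Ker g,\qquad \im f\simeq Q.$$

Suppose that $\Ker g$ is nonzero in heights $\geq h$, and let $V_\mu$ be a simple summand in its top height. The inclusion $V_\mu\to Y$ is a $TN_r^+$-map. In heights $\ge h$ the module $Y/\im f$ agrees with $\Ker g$, so the projection $Y\to Y/\im f\to V_\mu$ is a $TN_r^-$-map. The composite is the identity, so $\mu=\kappa$ by Corollary \ref{cor_pair}. But the only copy of $V_\kappa$ in $Y$ lies in $\im f$. This contradiction finishes the proof.
\end{proof}

\subsection{The main result}
For dominant $\kappa$, define integers $c(\kappa,\nu)$ by
$$\chi(\kappa)=\sum_\nu c(\kappa,\nu)\ch\bT(\nu).$$
Put $c(\kappa,\nu)=0$ if $\kappa$ is not dominant.

\begin{theorem}\label{thm_main}
Let $X\in Ver_p$ be arbitrary, with its summands in any order. Let $\lambda\in\Lambda$ and $D\ge0$, and choose $r\geq1$ with $p^r>D$. Choose $\xi\in p^r\mathcal X$ such that, with the notation $\mu^\sharp=\mu^\dagger+\xi$, the weight $\lambda^\sharp$ has gap at least $4D+2p$ and last entry at least $D+p$.
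\begin{enumerate}
\item If $\hgt\mu\le\hgt\lambda+D$, then $[M(\mu):L(\lambda)]$ is the coefficient of $[V_{\mu^\sharp}]$ in
$$
\Pi^{-1}\sum_\nu[\bT(\lambda^\sharp):\nabla(\nu)]\ \ov{\chi_\bL(\nu)}.
$$
\item In heights $\ge\hgt\lambda-D$ we have
$$
\ch L(\lambda)=\Pi\cdot\sum_{\mu\in\Lambda}c(\mu^\sharp,\lambda^\sharp)\,\ch M(\mu).
$$
\item For every nonzero term of height $\ge\hgt\lambda-D$ in (2), the weight $\mu^\sharp$ is a partition of $s=|\lambda^\sharp|$. For any such partition, $c(\mu^\sharp,\lambda^\sharp)$ is the coefficient of the Schur function $s_{(\mu^\sharp)^t}$ in the character of the simple $GL_s$-module of highest weight $(\lambda^\sharp)^t$.
\end{enumerate}
\end{theorem}
\begin{proof}
Note that $\mu^\sharp=(\mu-\xi)^\dagger$. By Lemma \ref{l_Q}(3), we may replace $\lambda$ and $\mu$ by $\lambda-\xi$ and $\mu-\xi$. So we assume $\xi=0$.

(1) Put $h=\hgt\lambda^\dagger-D$. By Theorem \ref{thm_tilting} and Lemma \ref{l_deep},
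$$
R\,\tau_{\lambda^\dagger}\equiv_h\ov{\ch\bT(\lambda^\dagger)}\equiv_h\Pi^{-1}R\sum_\nu[\bT(\lambda^\dagger):\nabla(\nu)]\,\ov{\chi_\bL(\nu)}.
$$
Divide by $R$ and take the coefficient of $[V_{\mu^\dagger}]$.

(2) Now put $h=\hgt\lambda^\dagger$. Let $\Gamma$ be the set of $\kappa\in\Lambda$ such that $\hgt\kappa\le h+D$ and $\deg\kappa-\deg\lambda^\dagger$ is a sum, possibly empty, of positive roots of $GL_k$. For $\kappa\in\Gamma$, the averages of corresponding blocks of $\kappa$ and $\lambda^\dagger$ differ by at most $D$. Every entry of an admissible block is within $p$ of the average. Hence $\gap\kappa\ge\gap\lambda^\dagger-2D-2p\ge2D$, and the last entry of $\kappa$ is nonnegative. So $\kappa$ is an $h$-deep partition.

All dominant $\nu\le\kappa$ are then $h$-deep. Apply the bar map to $\chi(\kappa)=\sum c(\kappa,\nu)\ch\bT(\nu)$ and divide by $R$. Lemma \ref{l_deep} and Theorem \ref{thm_tilting} give
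\begin{equation}\label{eq_inv}
\Pi^{-1}[V_\kappa]\equiv_h\sum_{\nu\in\Lambda}c(\kappa,\nu)\,\tau_\nu.
\end{equation}

For $f,g\in\widehat K$, let $\langle f,g\rangle$ be the coefficient of $[\on]$ in $\beta fg$. Then $\langle[V_\kappa],g\rangle$ is the coefficient of $[V_{\kappa^\dagger}]$ in $g$. Write
$$\ell=R^{-1}\ch L(\lambda)=\sum_\mu a_\mu[V_\mu].$$
Since $\ch L(\lambda)=\sum a_\mu\ch M(\mu)$, we have
$$\langle\tau_\nu,\ell\rangle=\sum_\mu a_\mu d_{\mu\nu^\dagger}=\delta_{\lambda,\nu^\dagger}.$$
The pairing $\langle f,\ell\rangle$ depends only on the part of $f$ in heights $\ge h$. Pairing \eqref{eq_inv} with $\ell$ therefore gives
$$\langle[V_\kappa],\Pi^{-1}\ell\rangle=c(\kappa,\lambda^\dagger)\quad\text{for }\kappa\in\Gamma.$$
For the remaining $\kappa\in\Lambda$ with $\hgt\kappa\le h+D$, both sides vanish for degree reasons. So $\Pi^{-1}\ell=\sum c(\mu^\dagger,\lambda^\dagger)[V_\mu]$ in heights $\geq\hgt\lambda-D$. Multiply by $\Pi R$.

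(3) The nonzero terms have $\mu^\dagger\in\Gamma$, so these weights are partitions. Donkin \cite{Do} proved that for partitions $\kappa,\nu$ of $s$ with at most $n$ rows, $[\bT(\nu):\nabla(\kappa)]$ equals the multiplicity of the simple $GL_s$-module of highest weight $\nu^t$ in $\nabla(\kappa^t)$. Partitions with at most $n$ rows form an upper set in the dominance order. So inverting the decomposition matrix commutes with restricting it to this set, which gives the claim.
\end{proof}

Riche and Williamson \cite{RW} proved the following, for all $p$. Let $\nu_0$ lie in the closed fundamental alcove, with stabilizer $W_{\nu_0}$ in the affine Weyl group. Let $w,w'$ be minimal in their cosets $S_nw$, $S_nw'$ and maximal in their cosets $wW_{\nu_0}$, $w'W_{\nu_0}$. Then
$$[\bT(w\cdot\nu_0):\nabla(w'\cdot\nu_0)]={}^pn_{w',w}(1),$$
where ${}^pn_{w',w}$ is the antispherical $p$-Kazhdan--Lusztig polynomial. Substituting this into Theorem \ref{thm_main}(1), we obtain:

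\begin{corollary}
For every $X$, each multiplicity $[M(\mu):L(\lambda)]$ is an explicit finite integer combination of values at $1$ of antispherical $p$-Kazhdan--Lusztig polynomials of type $\widetilde A_{n-1}$.
\end{corollary}

\begin{remark}
If $L(\lambda)$ is a $G$-module, it has finite length in $Ver_p$. So Theorem \ref{thm_main}(2) gives its whole character once $D$ is large. The highest weight of $L(\lambda)$ for any other ordering of the summands can then be read off as the component of greatest height for that ordering.
\end{remark}

\begin{ex}
Suppose that $m$ of the $n_i$ equal $1$ and the other $l$ equal $p-1$. Then $G=GL(m|l)$ and $n=m+(p-1)l$. Each $t_i=[X_i]$ is invertible, and $\deg$ identifies $\Lambda$ with the usual weight lattice $\Z^{m+l}$. The bar map substitutes $t_i$ for the variable of an even block, and $-\zeta t_i,\dots,-\zeta^{p-1}t_i$ for the variables of an odd block. Here $\zeta\in\mathbb C$ is a primitive $p$-th root of unity. Definition \ref{def_dagger} becomes
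$$
\mu^\dagger=-\mu-2\rho_G,\qquad \Pi=\prod_{\alpha>0\text{ odd}}(1+e^{-p\alpha})\prod_{\alpha>0\text{ root of }GL_l}(1-e^{-p\alpha})^{p-2},
$$
where $2\rho_G$ is the sum of the even positive roots minus the sum of the odd ones. So the simple characters of $GL(m|l)$ are determined by the tilting characters of $GL_{m+(p-1)l}$.
\end{ex}

\section{Projective modules for multiplicity free \texorpdfstring{$X$}{X}}\label{s_proj}

In this section $n_1<\dots<n_k$. Then $H_r=G$ and $Z_r(\mu)=M(\mu)$, and we drop the index $r$. Every element of $p\mathcal X$ is a character of $G$.

\subsection{A typical weight}
Let $\sigma\in\mathcal X$ be the dominant weight whose $i$-th block has the beads
$$p(k-i)+\{n_i-1,\dots,1,0\}.$$
The residue sets of its blocks are nested. In any such situation, the content determines the residue sets: if $A_i$ is the nested family, then each $A_j$ carries $\sum_i\min(n_i,n_j)$ beads, which is the most that blocks with distinct residues can put there. By Lemma \ref{l_q}, all admissible weights of that content are then obtained from one of them by multiplying by monomials in the $q_i^{\pm1}$.

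\begin{lemma}\label{l_sigma}
We have $\bT(\sigma)=\nabla(\sigma)$ and $\ch\Phi\bT(\sigma)=\ch M(\sigma)$.
\end{lemma}
\begin{proof}
A dominant weight $\nu\le\sigma$ has distinct nonnegative beads with the same sum as those of $\sigma$. In each residue class, the beads of $\sigma$ occupy the lowest nonnegative positions. So if $\nu$ also has the content of $\sigma$, then $\nu=\sigma$. This gives the first claim.

Now apply \eqref{eq_weyl} to $\sigma$. A term is nonzero only if each block $i$ receives one bead of each residue $c<n_i$. These cosets are represented exactly by the permutations that preserve the residues of the beads. By Lemma \ref{l_q} and the Vandermonde identity for each residue $c$, the sum in \eqref{eq_weyl} equals
$$
[V_\sigma]\prod_c\ \prod_{i<j,\ n_i>c}(1-y_j/y_i)=\Pi\,[V_\sigma].\qedhere
$$
\end{proof}

\subsection{Translation functors}
We move the beads of $\sigma$ in rounds $t=0,1,\dots$, each consisting of steps $s=1,\dots,p-1$. At step $s$ of round $t$, put $c=s-1-t\bmod p$ and $a=\#\{i:n_i\le s\}$. The step raises by one the bead of residue $c$ in each of the first $a$ blocks.

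Just before this step, block $i$ has the residues
$$\big(\{0,\dots,n_i-2\}\cup\{\max(n_i-1,s-1)\}\big)-t.$$
These sets are nested. Every block contains $c$, and exactly the first $a$ blocks miss $c+1$. So the step raises the $a$ highest beads of residue $c$, and the weight stays admissible and dominant.

Let $\sigma_t$ be the weight after $t$ rounds. By Lemma \ref{l_q}, $V_{\sigma_t}$ is invertible, and $|\sigma_t^{(i)}|=|\sigma^{(i)}|+t(p-n_i)$. From now on $t$ is divisible by $pn_1\cdots n_k$. Then $\sigma_t-\sigma\in p\mathcal X$ has entries $t(p-n_i)/n_i$ in block $i$. Since the $n_i$ strictly increase, $\gap\sigma_t\to\infty$.

To each step we attach a functor on $\mathcal T(\bG)$: project to the old content, tensor with $\Lambda^aE$, and project to the new content. By Pieri's rule, on Weyl characters of the old content it raises $a$ beads of residue $c$ in all possible ways. Let $\Theta_t$ be the composite over the first $t$ rounds, and let $\Theta_t^*$ be its biadjoint.

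\begin{lemma}\label{l_theta}
Let $\bM$ be a tilting module with the content of $\sigma$, all of whose weights have sum $|\sigma|$.
\begin{enumerate}
\item $\ch\Phi\Theta_t\bM=[V_{\sigma_t-\sigma}]\ch\Phi\bM$ and $\ch\Phi\Theta_t^*\Theta_t\bM=\ch\Phi\bM$.
\item There is a constant $C$, independent of $t$, such that all weights of $\Theta_t\bM$ are at most $\sigma_t+(C,0,\dots,0,-C)$.
\item $\bT(\sigma_t)$ is a summand of $\Theta_t\bT(\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq_weyl}, $R^{-1}\ov{\chi(\nu)}$ involves only weights with the content of $\nu$. So a step acts on $R^{-1}\ch\Phi(-)$ by multiplying by $\ov{\ch\Lambda^aE}$ and projecting to the new content. On $[V_\mu]$, this raises $a$ beads of residue $c$ in all ways that give an admissible weight. Exactly $a$ blocks have room, so there is exactly one way. The operation commutes with the $q_i$, and the adjoint step reverses it. This proves (1).

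(2) For a weight $\nu$ with beads $l_1,\dots,l_n$ and for $x\in\Z$, put
$$g_x(\nu)=\#\{(b,j):\ j\ge0,\ l_b-jp>x\}.$$
If $\nu$ has the content and the sum of $\sigma$, then $g_x(\nu)=g_x(\sigma)$ for large $|x|$. So there is $C'\ge0$ with $g_x(\nu)\le g_x(\sigma)+C'$ for all $x$ and all factors $\nabla(\nu)$ of $\bM$.

Let $\nu'$ be obtained from $\nu$ by raising $a$ beads of residue $c$. If $x\not\equiv c$, then $g_x(\nu')=g_x(\nu)$. If $x\equiv c$, then
$$g_x(\nu')\le\min\big(g_x(\nu)+a,\ g_{x-1}(\nu)\big),$$
with equality when the $a$ highest beads of residue $c$ are raised. By induction on the steps, $g_x(\nu)\le g_x(\sigma_t)+C'$ for all factors $\nabla(\nu)$ of $\Theta_t\bM$.

For dominant $\nu$ we have
$$
\sum_{x\le x'<x+p}g_{x'}(\nu)=\sum_b\max(l_b-x,0),\qquad l_1+\dots+l_j=\min_x\Big(jx+\sum_b\max(l_b-x,0)\Big).
$$
So the partial sums of $\nu$ exceed those of $\sigma_t$ by at most $C=pC'$.

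(3) For $\bM=\bT(\sigma)=\nabla(\sigma)$ we may take $C=0$. Moreover $\nabla(\sigma_t)$ is a factor of $\Theta_t\bM$, since all intermediate weights are dominant.
\end{proof}

\subsection{Projective modules as images of tilting modules}
Let $\mathcal I\subset\mathcal T(\bG)$ be the full subcategory of direct summands of the modules $\bT(\sigma)\otimes\bM$, for $\bM$ tilting.

\begin{theorem}\label{thm_proj}
Let $n_1<\dots<n_k$.
\begin{enumerate}
\item The functor $\Phi$ restricts to a full and essentially surjective functor from $\mathcal I$ to the category of projective $G$-modules. Every indecomposable projective module is $\Phi\bT(\nu)$ for a unique $\bT(\nu)\in\mathcal I$.
\item If $\kappa\in\Lambda$ and $\kappa-\sigma$ is dominant, then $\Phi\bT(\kappa)\simeq Q(\kappa)$.
\item Let $\lambda\in\Lambda$. Put $\mu^\sharp=\mu^\dagger+\xi$, where $\xi\in p\mathcal X$ is such that $\lambda^\sharp-\sigma$ is dominant. Then
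$$
\sum_\mu[P(\lambda):M(\mu)]\,\ch M(\mu^\sharp)=\ov{\ch\bT(\lambda^\sharp)}.
$$
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1. The module $M(\sigma)$ is simple and projective, and it is isomorphic to $\Phi\bT(\sigma)$.}

The module $Q(\sigma_t)=Q(\sigma)\otimes V_{\sigma_t-\sigma}$ has depth independent of $t$. So for large $t$, Theorem \ref{thm_tilting} and Lemmas \ref{l_sigma} and \ref{l_theta} give, coefficientwise,
$$
\ch Q(\sigma_t)\le\ch\Phi\bT(\sigma_t)\le\ch\Phi\Theta_t\bT(\sigma)=\ch M(\sigma_t).
$$
But $Q(\sigma_t)$ has the submodule $M(\sigma_t)$ and the quotient $Z'(\sigma_t)$. Hence all three modules coincide, and they are simple and projective. Twisting back, the same holds for $M(\sigma)$. A module with the character of a simple module is isomorphic to it. Therefore
$$
\Phi\bT(\sigma_t)\simeq\Phi\Theta_t\bT(\sigma)\simeq M(\sigma_t),\qquad \Phi\bT(\sigma)\simeq\Phi\Theta_t^*\Theta_t\bT(\sigma)\simeq M(\sigma).
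$$

\emph{Step 2. For every tilting $\bM$, the map $\Hom(\bT(\sigma),\bM)\to\Hom_G(M(\sigma),\Phi\bM)$ is onto.}

By Step 1 and BGG reciprocity, $d_{\mu\sigma}=\delta_{\mu\sigma}$. So the dimension $m$ of the target is the coefficient of $[V_\sigma]$ in $R^{-1}\ch\Phi\bM$. By \eqref{eq_weyl}, we may therefore assume that $\bM$ is as in Lemma \ref{l_theta}. Then $\Hom_G(M(\sigma_t),\Phi\Theta_t\bM)$ also has dimension $m$.

By Lemma \ref{l_theta}(2), $\Theta_t\bM$ is $(\hgt\sigma_t)$-deep for large $t$. By Theorem \ref{thm_lift}, every map $M(\sigma_t)\to\Phi\Theta_t\bM$ comes from a map $\bT(\sigma_t)\to\Theta_t\bM$. So the image of $\Hom(\Theta_t\bT(\sigma),\Theta_t\bM)$ under $\Phi$ has dimension $m$.

The functor $\Theta_t$ is a direct summand of the functor of tensoring with a fixed tilting module. Hence
\begin{equation}\label{eq_ideal}
\Phi f=0\ \Longrightarrow\ \Phi\Theta_tf=0.
\end{equation}
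Put $\bM'=\Theta_t^*\Theta_t\bT(\sigma)$. Adjunction identifies $\Hom(\bM',\bM)$ with $\Hom(\Theta_t\bT(\sigma),\Theta_t\bM)$, by sending $f$ to the composite of the unit with $\Theta_tf$. By \eqref{eq_ideal}, the image of $\Hom(\bM',\bM)$ under $\Phi$ has dimension at least $m$. So this image is all of $\Hom_G(\Phi\bM',\Phi\bM)$.

Finally, let $u:\bT(\sigma)\to\bM'$ be the unit of the other adjunction. The map $\Theta_tu$ is a split injection, so $\Phi u\neq0$ by \eqref{eq_ideal}. Thus $\Phi u$ is an isomorphism of simple modules. Composing with $u$ proves the claim.

\emph{Step 3. End of the proof.}

By Step 1, $\Phi$ sends $\mathcal I$ to projective modules. By Step 2 and rigidity, it is full on $\mathcal I$. A nonzero quotient of a local algebra is local, so $\Phi$ sends an indecomposable object of $\mathcal I$ to an indecomposable module or to zero. If two indecomposable objects have isomorphic nonzero images, then mutually inverse isomorphisms lift to maps with non-nilpotent composite. So the two objects are isomorphic.

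If $\kappa\in\Lambda$ and $\kappa-\sigma$ is dominant, then $\bT(\kappa)$ is a summand of $\bT(\sigma)\otimes\bT(\kappa-\sigma)$. Its image has $V_\kappa$ in the top height, so it is $Q(\kappa)$. This proves (2), and (3) follows from Lemma \ref{l_Q}.

Now let $\kappa\in\Lambda$ be arbitrary. Choose a dominant $\xi\in p\mathcal X$ such that $\kappa+\xi-\sigma$ is dominant. By (2),
$$
\Phi\big(\bT(\kappa+\xi)\otimes\bT(\sigma+\xi)^*\otimes\bT(\sigma)\big)\simeq Q(\kappa)\otimes M(\sigma)^*\otimes M(\sigma).
$$
This module surjects onto the projective module $Q(\kappa)$, and so contains it as a summand. Hence $Q(\kappa)$ is the image of an indecomposable object of $\mathcal I$. This proves (1).
\end{proof}

\begin{corollary}
Fix $n_1<\dots<n_k$. For all sufficiently large $p$, the multiplicities $[P(\lambda):M(\mu)]$ are given by Theorem \ref{thm_proj}(3), with the tilting character computed from ordinary antispherical Kazhdan--Lusztig polynomials.
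\end{corollary}
\begin{proof}
We can choose $\xi$ so that the first and last beads of $\lambda^\sharp$ differ by less than $3kp$. Then only a finite set of elements of the affine Weyl group, independent of $p$, occurs in the formula of \cite{RW}. For these elements ${}^pn_{w',w}=n_{w',w}$ when $p$ is large.
\end{proof}

\begin{remark}
When $X$ has repeated summands, Theorem \ref{thm_tilting} describes only the upper part of $\Phi\bT(\kappa)$. We do not know whether the whole module is indecomposable for all admissible $\kappa$ of large gap. The character formulas of Theorem \ref{thm_main} do not depend on this question.
\end{remark}

\end{document}
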